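\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\p{\partial}
\def\ve{\varepsilon}
\def\ls{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title[Shocks under the null condition]{On the formation of shocks under the null condition by pulses with small Sobolev norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the theorem of Christodoulou and Klainerman, quasilinear wave systems on $\R^{1+3}$ which satisfy the null condition have global solutions for small data that decay at infinity. We show that the decay hypothesis cannot be removed, even when the nonlinearity involves only derivatives of the unknown. For an explicit diagonal system with a quadratic null nonlinearity, in every dimension $n\geq3$ and for every $s$, we construct $C_c^\infty$ data of size $\ve$ in $H^{s+1}\times H^s$ which form a shock before the time $C\ve^{-2}\log^2(1/\ve)$. This time is optimal when $n\geq4$, and optimal up to logarithms when $n=3$. Weights $\jb{x}^\gamma$ with $\gamma<1/2$ do not prevent the shock. For $n=3$ we also obtain blow-up for a null system in which all components share one metric. As in Miao's work, the shock is produced from a weak pulse which starts far away and gains its intensity along the way.
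\end{abstract}

\maketitle

\section{Introduction}
This paper is concerned with the following \emph{quasilinear} system for four real functions $u=(\phi_1,\phi_2,\psi_1,\psi_2)$ on $\R^{1+n}$, $n\geq3$:
\begin{equation}\label{main}\tag{$\star$}
\begin{aligned}
\Box\phi_1=\Box\phi_2&=0,\\
(1+\p_y\psi_1)\,\Box\psi_1&=2Q_0(\phi_1,\p_y\psi_1)+2Q_0(\phi_2,\psi_2),\\
\Box\psi_2&=2Q_0(\phi_2,\psi_1).
\end{aligned}
\end{equation}
Here $\Box=\p_t^2-\Delta$, $\p_y=\p_t-\p_1$, and the classical null forms are
\[
Q_0(f,g)=\p_tf\,\p_tg-\nabla f\cdot\nabla g,\qquad Q_{\alpha\beta}(f,g)=\p_\alpha f\,\p_\beta g-\p_\beta f\,\p_\alpha g.
\]
We shall prove that \eqref{main} forms shocks from data which are as small as we please in any given Sobolev space.

\subsection{The null condition and the role of decay}
The system \eqref{main} has the form
\begin{equation}\label{general}
\Box u^I=G^{\alpha\beta}_{IJ}(\p u)\,\p_\alpha\p_\beta u^J+F^I(\p u),\qquad G^{\alpha\beta}_{IJ}=G^{\beta\alpha}_{IJ}=G^{\alpha\beta}_{JI},
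\end{equation}
where $G,F$ are smooth, $G(0)=0$ and $F=O(|\p u|^2)$. It is moreover \emph{diagonal}, that is, $G_{IJ}=0$ for $I\neq J$. One says that \eqref{general} satisfies the \emph{null condition} if the quadratic part of the right hand side vanishes on all plane waves $u=f(t-\omega\cdot x)$ with $|\omega|=1$. This holds for \eqref{main}.

For $n=3$, Christodoulou \cite{Ch86} and Klainerman \cite{K86} proved that the null condition gives global solutions for small data; see \cite{Kat} for symmetric systems. For $n\geq4$ no null condition is needed \cite{K80,K85}. In these theorems smallness is measured in norms which force decay at spatial infinity. The local theory needs only the translation invariant norm
\[
\|u[0]\|_s:=\|u(0)\|_{H^{s+1}}+\|\p_tu(0)\|_{H^s}.
\]
This leads to the following question, which to our knowledge has remained open.

\medskip
\emph{If \eqref{general} satisfies the null condition and $\|u[0]\|_s$ is small for a large $s$, is the solution global?}
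\medskip

We answer it in the negative.

\subsection{A geometric picture of the amplification}
Let a pulse $(\psi_1,\psi_2)$ move to the right through a small wave $\phi_2$ moving to the left. The two components feed each other at a rate equal to the derivative of $\phi_2$ along the ray. This rate changes sign and its integral is small, so that every gain is later undone.

Now let the pulse oscillate with half wavelength $\delta$. A translation of $\psi_1$ by $\delta$ then changes its sign. The wave $\phi_1$ enters the metric of $\psi_1$ and performs such a translation, and for this it only needs amplitude $\delta$. If the translation is made each time the rate changes sign, all the gains add up. A wave $\phi_2$ of amplitude $\eta$ then multiplies the pulse by $e^{c\eta T}$ in time $T$.

The wave $\phi_2$ is needed only in a thin tube around one ray, and it can be placed there at a cost of $\eta T^{1/2}$ in $H^s$. Thus the cost can be small while the gain is very large. Once the pulse is steep enough, its characteristics collapse.

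\subsection{Main results}
Throughout, $s$ is a positive integer.

\begin{MainTheorem}
Let $n\geq3$ and $s$ be given. There is a constant $C$ such that for all small $\ve>0$ there are data $u[0]\in C_c^\infty(\R^n)$ for \eqref{main} and a time $t_*$ with
\[
\|u[0]\|_s\leq\ve,\qquad t_*\leq C\ve^{-2}\log^2(1/\ve),
\]
for which no smooth solution exists on $[0,t_*]\times\R^n$.

More precisely, these data have a smooth solution in a cone $\mathcal K=\{0\leq t<t_*,\ |x-x_*|\leq c_*(t_*-t)\}$, and every smooth solution with these data agrees with it there. In $\mathcal K$ we have $|\p u|\leq C\ve$. Along a characteristic ending at $(t_*,x_*)$, the inverse density of the characteristics tends to zero and $|\p_y^2\psi_1|\to\infty$.
\end{MainTheorem}

The construction uses the fact that $\psi_1$ and $\psi_2$ have slightly different metrics. In three dimensions the answer remains negative without this feature. For complex functions $\theta_1,\theta_2,\phi,\psi$, put
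\[
h=\operatorname{Re}\big(\p_t\theta_1\,\overline{\p_t\theta_2}\big),\qquad c=1+h,\qquad P=\p_t^2-c^2\Delta,
\]
and consider
\begin{equation}\label{single}\tag{$\star\star$}
P\theta_1=P\theta_2=P\phi=0,\qquad P\psi=Q_{12}(\phi,\psi)+(\p_t\psi)^2-c^2\nabla\psi\cdot\nabla\psi .
\end{equation}
In real and imaginary parts, this is a system \eqref{general} with a single metric. Its only quadratic terms are $Q_{12}(\phi,\psi)+Q_0(\psi,\psi)$, so it satisfies the null condition.

\begin{theorem}\label{thm:single}
Let $n=3$ and let $s$ be given. There is a constant $C$ such that for all small $\ve>0$ there are $C_c^\infty$ data for \eqref{single}, with $\|u[0]\|_s\leq\ve$, for which no smooth solution exists on $[0,C\ve^{-60}]\times\R^3$.
\end{theorem}

The time in the Main Theorem is matched by a lower bound, which follows from standard tools.

\begin{theorem}\label{thm:lower}
Consider any system \eqref{general}, and let $s\geq2n+3$. There is $c_0>0$ such that, for small $\ve$, all data with $\|u[0]\|_s\leq\ve$ have a solution up to the time
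\[
c_0\,\ve^{-2}\log^2(1/\ve)\quad\text{if }n\geq4,\qquad\quad c_0\,\ve^{-2}/\log(1/\ve)\quad\text{if }n=3.
\]
\end{theorem}

\begin{remark}
\begin{enumerate}
\item For $n\geq4$ and $s\geq 2n+3$, the shortest lifespan of \eqref{main} among data of size $\ve$ is therefore exactly of order $\ve^{-2}\log^2(1/\ve)$. For $n=3$ it is $\ve^{-2+o(1)}$. For unweighted data, the null condition thus does not improve the general lower bound by any power of $\ve$.
\item Our data for \eqref{main} have size $O(T^{-1/2}\log T)$ and support in $\{|x|\leq3T\}$, with $T\to\infty$. They remain arbitrarily small after multiplication by $\jb{x}^\gamma$, for any $\gamma<1/2$.
\end{enumerate}
\end{remark}

\begin{remark}
Both examples are systems, and we do not decide the question for a single scalar equation. We do not exclude earlier singularities outside $\mathcal K$. In Theorem \ref{thm:single} the exponent $60$ is not optimized, and the singularity is not claimed to be a shock.
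\end{remark}

\subsection{Historical works}
When the null condition fails, small solutions in three dimensions can blow up \cite{Jo}. Alinhac \cite{Al} and Christodoulou \cite{Ch07} described singularities of quasilinear waves without symmetry as a collapse of the characteristic foliation; see also \cite{Sp}. Using the short pulse data of \cite{Ch09}, Miao and Yu \cite{MY} obtained shocks for a cubic equation, which satisfies the null condition trivially. Miao \cite{Mi} then made the initial intensity of the pulse arbitrarily weak, by starting it arbitrarily far away and proving estimates which are uniform in the distance. The intensity there is recovered by focusing, and the data are not small in $H^2\times H^1$.

On the side of global existence, the decay hypothesis has been weakened repeatedly. Pusateri and Shatah \cite{PS} use weights of order two. Anderson and Pasqualotto \cite{AP} allow data localized around several distant points. Gao and Yin \cite{GY} treat the Chaplygin gas with weights of any order greater than one. Zhang and Zhou \cite{ZZ} prove global existence under the null condition with almost scale invariant hypotheses, which include smallness of angular derivatives.

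Without any localization, global existence is known for wave maps \cite{Ta}, and for timelike minimal surfaces when $n\geq4$ \cite{St}. Ifrim and Tataru \cite{IT} conjectured it for cubic quasilinear dispersive flows in dimensions $n\geq2$ and proved it for Schr\"odinger flows. It has recently been obtained for gravity water waves \cite{IPT}. For cubic wave systems in three dimensions, Gao, Li and Yin \cite{GLY} prove almost global existence for unweighted data, and global existence with any positive weight. Our results show that both conclusions of \cite{GLY} fail once quadratic null forms are admitted. The closest instability result that we know is that of Anderson and Zbarsky \cite{AZ}, on the linear instability of certain traveling waves of semilinear null systems.

\subsection{New features of the proof}
Our shock construction shares the following features with \cite{Mi}. A weak short pulse travels for a long time, a linear effect builds up its intensity, the estimates do not depend on the travel time, and the shock is detected by the inverse density $\mu$ of \cite{Ch07}. To reach small Sobolev norms we need a linear effect which, unlike focusing, increases these norms.

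\begin{enumerate}
\item \emph{Amplification by a null form.} The sign changes described above defeat the cancellation in $Q_0$. They are an analogue of quasi-phase matching in nonlinear optics \cite{ABDP}.

\item \emph{Localization of plane waves.} A free wave can agree exactly with an oncoming plane wave along a null segment of length $T$, at the cost $T^{1/2}$. This reduces \eqref{main} to one space dimension. Cutting off a plane solution outside a thin domain of dependence is an idea of Lindblad \cite{Li}.

\item \emph{Bending of rays.} For \eqref{single} we use small waves, modeled on Brittingham's focus wave modes \cite{Br}, to bend a null geodesic into a circular arc. Along the arc the integral of the null form $Q_{12}$ can be large. The computation is the dual of the one for synchrotron radiation \cite{Sch}; testing waves along curved paths also appears in \cite{MS}. We conclude with Nirenberg's substitution (see \cite{K80}) and, as in \cite{BT}, by examining one Taylor coefficient of a solution which depends analytically on a parameter.
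\end{enumerate}

Below, $T$ is a large integer. Implicit constants may depend on $n$ and $s$, but never on $T$. We may assume $s>n/2$.

\section{The geometry near a null segment}
\subsection{Null coordinates and uniqueness}
Write $x=(x_1,x')$, $y=(t-x_1)/2$ and $v=(t+x_1)/2$. Then
\[
\Box=\p_y\p_v-\Delta',\qquad 2Q_0(f,g)=\p_vf\,\p_yg+\p_yf\,\p_vg-2\nabla'f\cdot\nabla'g .
\]
We set
\begin{equation}\label{sigma}
\sigma=y+T^{-4}v=\tfrac12(1-T^{-4})(c_*t-x_1),\qquad c_*=\frac{1+T^{-4}}{1-T^{-4}} .
\end{equation}
The hyperplane $\Sigma=\{\sigma=0\}$ is spacelike. We shall work in the tube
\[
\mathcal T=\{|\sigma|<\tfrac12T^{-2},\ |x'|<\tfrac12\}.
\]

We use finite speed of propagation in the following standard form; see \cite[Chapter 6]{Ho}. Suppose that, in a truncated backward cone of speed $c_*$, smooth functions $w^I$ satisfy
\[
|g_I^{\alpha\beta}\p_\alpha\p_\beta w^I|\leq C|\p w|\qquad\text{for each }I,
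\]
where the $g_I$ are smooth metrics close to the Minkowski metric, with propagation speeds less than $c_*$. If $w$ has zero Cauchy data on the base, then $w=0$ in the cone.

\subsection{Localization of plane waves}
Put $m=s+2$ and $K=3m$.

\begin{lemma}\label{lem:loc}
Let $F\in C_c^\infty((0,T))$ and $M=\|F\|_{C^{K+m}}$. There is a solution of $\Box\phi=0$, with smooth data supported in $\{|x|\leq3T\}$, such that
\[
\phi=F^{(K+1)}(v)\ \text{ in }\mathcal T,\qquad \|\phi[0]\|_s+\|\p\phi\|_{L^\infty(\R^{1+n})}\ls MT^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\chi(x')$ be smooth, equal to $1$ for $|x'|\leq1$ and to $0$ for $|x'|\geq2$. Define
\[
\widetilde\Phi=\sum_{j=0}^K\frac{y^j}{j!}\,(\Delta')^j\chi(x')\,F^{(K-j)}(v).
\]
When $\Box$ is applied the sum telescopes, and
\[
\Box\widetilde\Phi=-\mathcal E,\qquad \mathcal E=\frac{y^K}{K!}(\Delta')^{K+1}\chi(x')F(v).
\]
Let $\Phi$ be the free wave with the same Cauchy data as $\widetilde\Phi$ on $\Sigma$, and put $\phi=\p_v\Phi$. These Cauchy data are supported in $\{0\leq v\leq T,\ |x'|\leq2\}$, which gives the support statement.

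For $|x'|\leq1$ the Cauchy data are those of the plane wave $F^{(K)}(v)$. If a point $(y,v,x')$ is causally related to $(\tilde y,\tilde v,\tilde x')\in\Sigma$, then
\[
|x'-\tilde x'|^2\leq4(y-\tilde y)(v-\tilde v)\leq T^4\big(y-\tilde y+T^{-4}(v-\tilde v)\big)^2=T^4\sigma^2 .
\]
Hence $\Phi=F^{(K)}(v)$ in $\mathcal T$.

To estimate the norm, use the coordinates $(\sigma,v,x')$. The vectorfield $D=\p_v-T^{-4}\p_y$ is tangent to $\Sigma$. The difference $w=\Phi-\widetilde\Phi$ has zero Cauchy data on $\Sigma$, and
\[
T^{-4}\p_\sigma^2w=-\p_\sigma Dw+\Delta'w+\mathcal E .
\]
By induction on the number of $\p_\sigma$'s, each derivative of $w$ of order at most $m$ is, on $\Sigma$, a linear combination of derivatives of $\mathcal E$ of order at most $m$, with coefficients $O(T^{4m})$. On $\Sigma\cap\operatorname{supp}\mathcal E$ we have $|y|\leq T^{-3}$, so these derivatives of $\mathcal E$ are $O(MT^{-3(K-m)})=O(MT^{-6m})$.

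Thus all derivatives of $\Phi$ of order at most $m$ are $O(M)$ on $\Sigma$, and they are supported there in a set of measure $O(T)$. The energy of a free wave at $t=0$ equals its energy flux through $\Sigma$. Applying this to the derivatives of $\Phi$ of order at most $s+1$ gives $\|\phi[0]\|_s\ls MT^{1/2}$. The $L^\infty$ bound follows from conservation of energy and Sobolev's inequality.
\end{proof}

\section{Initial data and the main estimates}
\subsection{The oncoming waves}
We fix \emph{seed functions} $a_0,b_0\in C_c^\infty((0,1))$, with $b_0\not\equiv0$, such that
\begin{gather}
\int v^ja_0\,dv=\int v^jb_0\,dv=0\qquad(0\leq j\leq K),\label{moments}\\
a_0=0\ \text{ where }b_0'>0,\qquad a_0=1\ \text{ where }b_0'<0.\label{switch}
\end{gather}
To find them, take a bump function which increases, is constant on an interval, and then decreases. Let $b_0$ be a nontrivial combination, satisfying \eqref{moments}, of $K+2$ translates of this bump with disjoint supports in $(0,\frac12)$. The closures of $\{b_0'>0\}$ and $\{b_0'<0\}$ are disjoint, so there is a function in $C_c^\infty((0,\frac12))$ satisfying \eqref{switch}. We correct its moments by adding a function supported in $(\frac12,1)$.

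Define
\[
a(v)=\sum_{j=1}^{T-2}a_0(v-j)+T^3a_0(v-T+1),\qquad b(v)=\sum_{j=1}^{T-2}b_0(v-j),
\]
and
\[
\delta=T^{-10},\qquad A(v)=\delta^{s+2}\exp\Big(\eta\int_{-\infty}^v|b'|\Big),\qquad \eta=\frac{(10s+18)\log T}{(T-2)\|b_0'\|_{L^1}} .
\]
The constant $\eta$ is chosen so that $A(T-1)=T^{-2}$.

By \eqref{moments}, $a_0$ and $b_0$ are derivatives of order $K+1$ of functions in $C_c^\infty((0,1))$. Lemma \ref{lem:loc} therefore provides free waves with
\begin{equation}\label{pumps}
\phi_1=-\delta\,a(v),\qquad \phi_2=\eta\,b(v)\qquad\text{in }\mathcal T,
\end{equation}
and
\begin{equation}\label{pumpsize}
\|\phi_1[0]\|_s+\|\p\phi_1\|_{L^\infty}\ls T^{-6},\qquad \|\phi_2[0]\|_s+\|\p\phi_2\|_{L^\infty}\ls T^{-1/2}\log T .
\end{equation}

\subsection{The short pulse}
Suppose that $\phi_1,\phi_2$ are given by the formulas \eqref{pumps} and that $\psi_1,\psi_2$ do not depend on $x'$. In terms of $p_i=\p_y\psi_i$ and $Y=y/\delta$, the system \eqref{main} reads
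\begin{equation}\label{plane}
(1+p_1)\p_vp_1+a'\p_Yp_1=\eta b'p_2,\qquad \p_vp_2=\eta b'p_1 .
\end{equation}
Let $\chi_0\in C_c^\infty((0,1))$ satisfy $0\leq\chi_0\leq1$, with $\chi_0=1$ on $[\frac14,\frac34]$. For $v\leq1$, where $a=b=0$, we take
\begin{equation}\label{pulse}
p_1=p_2=\delta^{s+2}g(Y),\qquad g(Y)=\chi_0(Y/T^2)\sin\pi Y .
\end{equation}
Note that $|g|\leq1$, $|g'|\leq4$, and $g(Y-1)=-g(Y)+O(T^{-2})$. By \eqref{switch},
\begin{equation}\label{matching}
b'g(Y)=|b'|\,g(Y-a)+O(T^{-2}),\qquad b'g(Y-a)=|b'|\,g(Y)+O(T^{-2}).
\end{equation}

\subsection{Estimates uniform in the travel time}
\begin{proposition}\label{prop:amp}
The problem \eqref{plane}, \eqref{pulse} has a smooth solution for $v\leq T-1$. It is supported in $\{|Y|\ls T^2\}$ and satisfies
\begin{gather}
|p_i|,\ |\p_Yp_i|\leq5A(v),\label{C1}\\
|p_1-A(v)g(Y-a(v))|+|p_2-A(v)g(Y)|\ls T^{-1}A(v).\label{C0}
\end{gather}
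\end{proposition}

\begin{proof}
With $v$ as time, \eqref{plane} is a diagonal hyperbolic system. Its solution stays smooth as long as its $C^1$ norm is bounded and $|p_1|\leq\frac12$. For $v\leq T-1$ we have $|a'|+|b'|\ls1$ and $A\leq T^{-2}$.

Let $L=\p_v+a'(1+p_1)^{-1}\p_Y$. Then
\[
Lp_1=\frac{\eta b'p_2}{1+p_1},\qquad L\p_Yp_1=\frac{\eta b'\p_Yp_2}{1+p_1}+\frac{a'(\p_Yp_1)^2-\eta b'p_2\,\p_Yp_1}{(1+p_1)^2},\qquad \p_v\p_Yp_2=\eta b'\p_Yp_1 .
\]
Let $M(v)$ be the largest of the four norms $\|p_i(v)\|_{L^\infty}$, $\|\p_Yp_i(v)\|_{L^\infty}$. Under the bootstrap assumption $M\leq8A$, integration along the characteristics gives
\[
M(v)\leq4A(1)+\int_1^v\big(\eta|b'|+CT^{-2}\big)M\,dv' .
\]
Hence $M\leq4e^{C/T}A\leq5A$. This closes the bootstrap and proves existence and \eqref{C1}. The support statement holds because the characteristic speeds are bounded.

Let $e_1,e_2$ be the two differences in \eqref{C0}. By \eqref{plane} and \eqref{C1}, $|p_1\p_vp_1|\ls A^2\leq T^{-2}A$. Using $A'=\eta|b'|A$ and \eqref{matching}, we obtain
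\[
(\p_v+a'\p_Y)e_1=\eta b'e_2+O(T^{-2}A),\qquad \p_ve_2=\eta b'e_1+O(T^{-2}A).
\]
Both differences vanish at $v=1$. Gronwall's inequality gives
\[
\max_i\|e_i(v)\|_{L^\infty}\ls\int_1^v\frac{A(v)}{A(v')}\,T^{-2}A(v')\,dv'\leq T^{-1}A(v).\qedhere
\]
\end{proof}

\section{The behavior of the inverse density function}
Put $q(Y)=p_1(T-1,Y)$. By \eqref{C0}, $q=T^{-2}(g+O(T^{-1}))$. Since $g$ rises from $-1$ to $1$ over some interval of length one,
\begin{equation}\label{steep}
\max q'\geq T^{-2}.
\end{equation}
For $v\geq T-1$ we have $b=0$. Thus $p_2$ no longer depends on $v$, and $p_1$ equals $q(Y_0)$ on the characteristic
\begin{equation}\label{char}
Y(v,Y_0)=Y_0+\frac{T^3a_0(v-T+1)}{1+q(Y_0)} .
\end{equation}
The \emph{inverse density} of these curves is
\begin{equation}\label{mu}
\mu=\frac{\p Y}{\p Y_0}=1-\frac{T^3a_0(v-T+1)\,q'(Y_0)}{(1+q(Y_0))^2}.
\end{equation}

\begin{proposition}\label{prop:shock}
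There is $t_*\in(0,T+1)$ such that the solution of \eqref{plane}, \eqref{pulse} is smooth in $\{t<t_*\}$ and supported in $\{|y|\ls T^{-7}\}$. Along one of the curves \eqref{char}, $\mu\to0$ and $|\p_Yp_1|\to\infty$ as $t\to t_*$.
\end{proposition}

\begin{proof}
The function $a_0$ takes the value $1$. By \eqref{steep} and \eqref{mu}, the zero set of $\mu$ is therefore a nonempty compact subset of $(T-1,T)\times\operatorname{supp}q$. Let $t_*$ be the minimum of $t=v+\delta Y(v,Y_0)$ on this set.

Use \eqref{char} to define curves for all $v\in\R$. Since $|\delta\p_vY|\ls T^{-7}$, the time $t$ increases along each of them, and so $\mu>0$ for $t<t_*$. At a fixed $t<t_*$, the map $Y_0\mapsto Y$ has derivative $\mu/(1+\delta\p_vY)>0$ and differs from the identity by $O(T^3)$. It is thus a diffeomorphism of $\R$.

Hence $p_1=q(Y_0)$ defines a smooth solution in $\{t<t_*,\ v\geq T-1\}$. It joins smoothly with the solution of Proposition \ref{prop:amp}, because $a=b=0$ near $v=T-1$. On its support $|y|\ls\delta T^3=T^{-7}$. Finally, $\p_Yp_1=q'(Y_0)/\mu$, and $q'(Y_0)\neq0$ on a curve where $\mu$ vanishes.
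\end{proof}

\section{Completion of the proof of the Main Theorem}
For $0\leq t<t_*$ define
\[
\psi_i^\flat(y,v)=\int_{-\infty}^yp_i(v,y'/\delta)\,dy' .
\]
The path of integration lies in $\{t<t_*\}$, so $\psi^\flat$ is smooth.

\medskip
\emph{Step 1. The solution in the cone.} We claim that $\psi^\flat=0$ where $t\geq0$ and $\sigma\leq0$. At such a point $v\geq0$ and $y\leq-T^{-4}v$. If $v\leq1$, the claim follows from \eqref{pulse}. If $v\geq1$, it follows from the support statement in Proposition \ref{prop:shock}.

Let $(t_*,x_*)$, with $x_*'=0$, be the end point of the characteristic in Proposition \ref{prop:shock}. The value $\sigma_*$ of $\sigma$ at this point lies in $(0,2T^{-3}]$. Define $\mathcal K$ as in the Main Theorem, with $c_*$ given by \eqref{sigma}. At a point of $\mathcal K$, the number
\[
c_*(t_*-t)-(x_{*1}-x_1)=\frac{2(\sigma_*-\sigma)}{1-T^{-4}}
\]
is nonnegative, and $|x'|^2\leq c_*^2(t_*-t)^2-(x_{*1}-x_1)^2\ls T(\sigma_*-\sigma)$. Therefore
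\begin{equation}\label{thin}
\mathcal K\cap\{\sigma\geq0\}\subset\{0\leq\sigma\leq2T^{-3},\ |x'|\ls T^{-1}\}\subset\mathcal T .
\end{equation}
On this set \eqref{pumps} holds, and in the rest of $\mathcal K$ we have $\psi^\flat=0$. Thus $(\phi_1,\phi_2,\psi_1^\flat,\psi_2^\flat)$ solves \eqref{main} in all of $\mathcal K$.

The characteristic ending at the vertex has speed $1+O(T^{-7})<c_*$, so it lies in $\mathcal K$. Along it $\mu\to0$ and $|\p_y^2\psi_1^\flat|\to\infty$.

The first derivatives of $\psi^\flat$ are $O(T^{-2})$. For $\p_y\psi_i^\flat=p_i$ this is clear. For $\p_v\psi_i^\flat$ it follows from \eqref{plane} and \eqref{C1} when $v\leq T-1$. When $v\geq T-1$ we have $\p_v\psi^\flat_1=-\delta a'\log(1+p_1)$ and $\p_v\psi_2^\flat=0$.

\medskip
\emph{Step 2. The data.} For $\phi_1,\phi_2$ we take the data already constructed. For $\psi_1,\psi_2$ we multiply the data of $\psi^\flat$ by a cutoff equal to $1$ for $|x|\leq1$ and supported in $\{|x|\leq2\}$. By \eqref{thin}, this changes nothing on the base of $\mathcal K$. By \eqref{pulse}, the resulting data have norm $O(\delta^2)$. Together with \eqref{pumpsize}, this gives
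\[
\|u[0]\|_s+\|\p u\|_{L^\infty(\mathcal K)}\ls T^{-1/2}\log T .
\]
The left hand side is at most $\ve$ if $T=\lceil C\ve^{-2}\log^2(1/\ve)\rceil$ with $C$ large.

\medskip
\emph{Step 3. Uniqueness.} Take any smooth solution with these data. Its first two components are $\phi_1,\phi_2$. In $\mathcal K$, the difference $w=\psi-\psi^\flat$ satisfies
\begin{align*}
(1+p_1)\Box w_1-2Q_0(\phi_1,\p_yw_1)&=2Q_0(\phi_2,w_2)-\p_yw_1\,\Box\psi_1,\\
\Box w_2&=2Q_0(\phi_2,w_1).
\end{align*}
By \eqref{pumpsize}, the propagation speeds of the operators on the left are $1+O(T^{-6})<c_*$. Hence $w=0$ in every truncation of $\mathcal K$. In particular, the solution cannot be smooth at $(t_*,x_*)$. This proves the Main Theorem. \qed

\section{Systems with a single metric}
In this section $n=3$ and the notation is that of \eqref{single}. Only a finite number of derivatives, depending on $s$, will be estimated. Set
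\[
\kappa=T^{-7/5},\qquad \omega(t)=(\cos\kappa t,\sin\kappa t,0),\qquad \nu(t)=(-\sin\kappa t,\cos\kappa t,0),\qquad X(t)=\int_0^t\omega .
\]
Let $R_t$ be the rotation which takes $(e_1,e_2,e_3)$ to $(\omega,\nu,e_3)$. The rays of $P$ are the solutions of
\begin{equation}\label{rays}
\dot x=c\,\xi/|\xi|,\qquad \dot\xi=-|\xi|\nabla h .
\end{equation}
If $h$ were equal to
\[
h_0(t,x)=-\kappa\,(x-X(t))\cdot\nu(t),
\]
then the circular arc $(X,\omega)$ would be a ray.

\subsection{Construction of the metric}
\begin{lemma}\label{lem:metric}
The equations $P\theta_1=P\theta_2=0$ have a smooth solution on $[0,T]\times\R^3$, with $C_c^\infty$ data satisfying $\|\theta[0]\|_s\ls T^{-1/5}$, such that $h$ and its derivatives are $O(\kappa)$ and
\begin{equation}\label{Ebound}
\int_0^TE(t)\,dt\ls T^{-6/5},\qquad E(t):=\|(h-h_0)(t)\|_{C^2(\{|x-X(t)|\leq T^{-1/10}\})}.
\end{equation}
\end{lemma}

\begin{proof}
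\emph{Step 1. Free waves.} Write $k=(k_1,k')\in\R^3$. Choose $\rho_1\in C_c^\infty(\R^2)$, supported near $0$, with integral $1$ and with vanishing moments of orders $1,\dots,24$. Put $\rho_2=-i\p_{k_2}\rho_1$. The surface $|k|+k_1=1$ is the paraboloid $k_1=(1-|k'|^2)/2$. So we can choose $m_j\in C_c^\infty(\R^3)$, supported near $e_1/2$, such that for all test functions $f$
\[
2\pi\int m_j(k)\,\delta_0(|k|+k_1-1)f(k)\,dk=\int\rho_j(k')\,f\big(\tfrac{1-|k'|^2}{2},k'\big)\,dk',
\]
where $\delta_0$ is the Dirac mass. With $\chi\in C_c^\infty((-2,3))$ equal to $1$ on $[-1,2]$, define the free waves
\begin{align*}
W_j(t,x)&=\int e^{i(t|k|+k\cdot x)}\frac{m_j(k)}{i|k|}\,dk,\\
\theta_j^0(t,x)&=\kappa^{1/2}\int\chi(\tau/T)\,e^{i\tau}\,W_j\big(t-\tau,R_\tau^{-1}(x-X(\tau))\big)\,d\tau .
\end{align*}

Let $\mathcal C=\{\vartheta\in\mathbb S^2:|\vartheta-e_1|\leq\frac15\}$, and let $D(\tau)$ be the distance from $x$ to the cap $X(\tau)-(t-\tau)\mathcal C$. By stationary phase, $W_j$ and its derivatives are $O(\jb{t}^{-1}\jb{|t|-|x|}^{-N})$ for every $N$. They decay rapidly outside a small conic neighborhood of the line $x=-te_1$. Hence the integrand in $\theta_j^0$, and each of its derivatives, is $O(\jb{t-\tau}^{-1}\jb{D(\tau)}^{-N})$.

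Given $\vartheta,\vartheta'\in\mathcal C$, project the points $X(\tau)-(t-\tau)\vartheta$ and $X(\tau')-(t-\tau')\vartheta'$ on the direction of $\vartheta+\vartheta'$. The projections are at least $|\tau-\tau'|$ apart. Thus $D(\tau)+D(\tau')\geq|\tau-\tau'|$, and so $\int\jb{D}^{-2}d\tau\ls1$. Also $|x-X(t)|\leq2|t-\tau|+D(\tau)$. It follows that, for $0\leq t\leq T$,
\begin{equation}\label{pointwise}
|\p^\gamma\theta_j^0(t,x)|\ls\kappa^{1/2}\jb{x-X(t)}^{-1},
\end{equation}
with rapid decay for $|x|\geq20T$. Consequently these derivatives are $O((\kappa T)^{1/2})=O(T^{-1/5})$ in $L^2$, and $O(\kappa^{1/2})$ in $L^6\cap L^\infty$.

\medskip
\emph{Step 2. The profile near the arc.} Let $x=X(t)+R_t\zeta$ with $|\zeta|\leq1$, and put $r=t-\tau$. Then
\[
R_\tau^{-1}(x-X(\tau))=\zeta+re_1+O(\kappa\jb{r}^2).
\]
At such points $W_j(r,\cdot)$ and its derivatives decay rapidly in $r$. Therefore, up to an error $O(\kappa)$ in $C^2$,
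\[
\kappa^{-1/2}\p_t\theta_j^0=e^{it}\int e^{-ir}(\p_tW_j)(r,\zeta+re_1)\,dr=e^{i(t+\zeta_1/2)}\int\rho_j(k')e^{i(\zeta'\cdot k'-\zeta_1|k'|^2/2)}dk'.
\]
By the moment conditions, the last integral is $1+O(|\zeta|^{12})$ for $j=1$, and $-\zeta_2+O(|\zeta|^{12})$ for $j=2$. Since $h_0=-\kappa\zeta_2$, we obtain
\begin{equation}\label{freeh}
\big\|\operatorname{Re}(\p_t\theta_1^0\,\overline{\p_t\theta_2^0})-h_0\big\|_{C^2(\{|\zeta|\leq T^{-1/10}\})}\ls\kappa T^{-1}.
\end{equation}

\medskip
\emph{Step 3. The nonlinear correction.} Cut off the data of $\theta^0$ outside $\{|x|\leq20T\}$. This changes them by $O(T^{-N})$ in each Sobolev norm, for every $N$. Let $\theta=\theta^0+\theta'$ be the nonlinear solution with these data, so that $P\theta'=(c^2-1)\Delta\theta^0$.

Let $l$ be large. As long as $\|\p\theta'\|_{H^l}\leq\kappa^{1/2}$, the energy inequality and the $L^6\cap L^\infty$ bounds of Step 1 give
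\[
\|\p\theta'(t)\|_{H^l}\ls T^{-N}+\int_0^t\big(\kappa\|\p\theta'\|_{H^l}+\kappa^{3/2}\big)dt' .
\]
Since $\kappa T\ll1$, the solution exists on $[0,T]$ and $\|\p\theta'\|_{H^l}\ls T\kappa^{3/2}\ll\kappa^{1/2}$. In particular, $h$ and its derivatives are $O(\kappa)$.

Moreover, $\Box\theta'=(c^2-1)\Delta\theta$ is $O(\kappa^{3/2})$ in $H^{l-1}$. The Strichartz estimate for the pair $(5/2,\infty)$, recalled in \eqref{strichartz} below, gives $\|\p\theta'\|_{L^{5/2}([0,T];C^2)}\ls T\kappa^{3/2}$. Thus $\theta'$ changes $h$ in $L^1([0,T];C^2)$ by
\[
O(\kappa^{1/2}\cdot T^{3/5}\cdot T\kappa^{3/2})=O(T^{-6/5}).
\]
With \eqref{freeh}, this proves \eqref{Ebound}.
\end{proof}

\subsection{The optical function}
We call a function \emph{tame} if it and each of its derivatives are bounded by a power of $T$. The power may depend on the order of the derivative.

\begin{lemma}\label{lem:optical}
The rays \eqref{rays} with $x(0)=x_0$, $|x_0|\leq T^{-1/5}$, and $\xi(0)=e_1$ foliate a tube over $[0,T]$. Each of them satisfies
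\begin{equation}\label{close}
\int_0^T\big(|\dot x-\omega|+|\xi-\omega|+|h(t,x(t))|\big)\,dt\ls T^{-1/5}.
\end{equation}
The map $(t,x_0)\mapsto(t,x)$ and its inverse are tame. The function $S=x_0\cdot e_1$ satisfies
\[
\p_tS+c|\nabla S|=0,\qquad\nabla S=\xi,\qquad|PS|\ls T^{-6/5}.
\]
\end{lemma}

\begin{proof}
Put $e=x-X$ and $f=\xi-\omega$. As long as $|e|\leq T^{-1/10}$ and $|f|\leq\frac12$, we have
\[
|\dot f|\ls\kappa|f|+E,\qquad |\dot e|\ls|f|+|h|,\qquad|h|\leq\kappa|e|+E .
\]
By \eqref{Ebound} and Gronwall's inequality, $|f|\ls T^{-6/5}$ and $|e|\ls T^{-1/5}$. These bounds therefore hold on $[0,T]$, and \eqref{close} follows.

Since $\nabla^2h_0=0$, a solution $(x^\sharp,\xi^\sharp)$ of the linearization of \eqref{rays} satisfies
\[
|\dot x^\sharp|\ls|\xi^\sharp|+\kappa|x^\sharp|,\qquad|\dot\xi^\sharp|\ls\kappa|\xi^\sharp|+E|x^\sharp| .
\]
Thus the linearized flow between any two times is bounded in the norm $|x^\sharp|+T|\xi^\sharp|$. Taking $\xi^\sharp(0)=0$, we find
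\[
\p\xi/\p x_0=O(T^{-6/5}),\qquad \p x/\p x_0=I+O(T^{-1/5}).
\]
So $x_0\mapsto x(t)$ is a diffeomorphism from the ball onto its image. Higher derivatives solve the linearized system with sources built from lower ones, and are tame by induction.

The eikonal equation and the identity $\nabla S=\xi$ are given by the method of characteristics. Hence $\nabla^2S=O(T^{-6/5})$. Differentiating the eikonal equation, and using $|\p h|\ls\kappa$, we get the same bound for $\p_t\nabla S$ and $\p_t^2S$.
\end{proof}

\subsection{The null form along a bent ray}
Let $(x(t),\xi(t))$ be the ray with $x_0=0$. For an interval $I\subset[0,T]$, put
\[
\Gamma_I[\phi]=-\int_I\frac{Q_{12}(\phi,S)}{2c|\xi|}(t,x(t))\,dt .
\]

\begin{proposition}\label{prop:gain}
There is a solution of $P\phi=0$ on $[0,T]\times\R^3$, with $C_c^\infty$ data, such that $\|\phi[0]\|_s\ls1$, the derivatives of $\phi$ are $O(1)$, and
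\[
|\Gamma_{[0,T]}[\phi]|\gtrsim T^{1/30}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1. An upper bound on the arc.} For $k\in\R^3\setminus\{0\}$ let
\[
M_I(k)=\int_Ik\cdot\nu(t)\,e^{i\Phi(t)}dt,\qquad \Phi(t)=k\cdot X(t)-t|k| .
\]
Put $j(t)=\big|k/|k|-\omega(t)\big|$ and $d(k)=\min_{[0,T]}j$. Then
\[
\Phi'=-\tfrac12|k|j^2,\qquad \Phi''=\kappa\,k\cdot\nu,\qquad|k\cdot\nu|\leq|k|j,\qquad |\{t\in[0,T]:j(t)\leq r\}|\ls r/\kappa .
\]
The set $I\cap\{j\geq r\}$ consists of a bounded number of intervals. An integration by parts bounds its contribution to $M_I$ by
\begin{equation}\label{tail}
Cr^{-1}+C\int_{\{j\geq r\}}\kappa j^{-2}dt\ls r^{-1}.
\end{equation}
The set $\{j<r\}$ contributes $O(|k|r^2/\kappa)$, and it is empty if $r\leq d(k)$. Taking $r=\max(\kappa^{1/3},d(k))$, we get, uniformly in $I$,
\begin{equation}\label{Mupper}
|M_I(k)|\ls\jb{k}\big(\kappa^{1/3}+d(k)\big)^{-1}.
\end{equation}

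\medskip
\emph{Step 2. A lower bound on the arc.} For a small constant $c_1>0$, let
\[
\mathcal S=\{(\rho\cos\alpha,\rho\sin\alpha,k_3):\ 1\leq\rho\leq2,\ \tfrac13\kappa T\leq\alpha\leq\tfrac23\kappa T,\ |k_3|\leq c_1\kappa^{1/3}\}.
\]
For $k\in\mathcal S$, substitute $\kappa t-\alpha=\kappa^{1/3}\tau$. The range of $\tau$ contains $\{|\tau|\leq\frac13T\kappa^{2/3}\}$, and $T\kappa^{2/3}=T^{1/15}$. We have
\[
k\cdot\nu=-\rho\sin(\kappa^{1/3}\tau),\qquad \Phi=\text{const}-\tfrac16\rho\tau^3+O\big(c_1^2|\tau|+\kappa^{2/3}|\tau|^5\big).
\]
We use \eqref{tail} for $|\tau|\geq R$. This gives, as $T\to\infty$,
\[
\kappa^{1/3}|M_{[0,T]}(k)|=\rho\,\Big|\int_{-R}^R\tau e^{-i\rho\tau^3/6}d\tau\Big|+O(R^{-1})+O(c_1^2R^3)+o(1).
\]
The improper integral $\int_0^\infty\tau\sin\tau^3\,d\tau=\frac13\int_0^\infty r^{-1/3}\sin r\,dr$ is positive. Fixing $R$ large and then $c_1$ small, we conclude that
\begin{equation}\label{Mlower}
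|M_{[0,T]}(k)|\gtrsim\kappa^{-1/3}\ \text{ on }\mathcal S,\qquad|\mathcal S|\sim T\kappa^{4/3}.
\end{equation}

\medskip
\emph{Step 3. Free waves on the true ray.} By \eqref{close}, the function $e^{ik\cdot(x(t)-X(t))}-1$ has supremum and total variation $O(|k|T^{-1/5})$. Also $\xi/(c|\xi|)-\omega$ is $O(T^{-1/5})$ in $L^1([0,T])$. An integration by parts and \eqref{Mupper} give
\begin{equation}\label{transfer}
\Gamma_I\big[e^{i(k\cdot x-t|k|)}\big]=\tfrac i2M_I(k)+O\Big(T^{-1/5}\jb{k}^2\big(\kappa^{1/3}+d(k)\big)^{-1}\Big).
\end{equation}
The subset $\{d\leq r\}$ of $\mathbb S^2$ has area $O(\kappa Tr+r^2)$. Hence
\[
\int_{\mathbb S^2}(\kappa^{1/3}+d)^{-2}\ls T\kappa^{2/3}+\log T\ls T^{1/15}.
\]
By the Cauchy--Schwarz inequality, every free wave $\phi$ therefore satisfies, for any time $t'$,
\begin{equation}\label{Gupper}
|\Gamma_I[\phi]|\ls T^{1/30}\big(\|\phi(t')\|_{H^4}+\|\p_t\phi(t')\|_{H^4}\big).
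\end{equation}
Here the waves $e^{i(k\cdot x+t|k|)}$ are handled by complex conjugation, and we use that $|k|^{-1}$ is locally square integrable.

On the other hand, let
\[
\phi^0=|\mathcal S|^{-1/2}\int_{\mathcal S}\varsigma(k)\,e^{i(k\cdot x-t|k|)}dk,
\]
where $|\varsigma|=1$ and $\varsigma$ cancels the argument of \eqref{transfer} for $I=[0,T]$. Every Sobolev norm of $\phi^0$ is $O(1)$. By \eqref{Mlower},
\[
|\Gamma_{[0,T]}[\phi^0]|\gtrsim\kappa^{-1/3}|\mathcal S|^{1/2}\sim T^{1/30}.
\]
Both properties persist if the data of $\phi^0$ are cut off at a sufficiently large radius, and we do so.

\medskip
\emph{Step 4. Solutions of $P\phi=0$.} Let $\phi$ solve $P\phi=0$ with the data of $\phi^0$. By Lemma \ref{lem:metric} and the energy inequality, the Sobolev norms of $\p\phi$ are $O(1)$ on $[0,T]$. Thus $\Box\phi=(c^2-1)\Delta\phi$ is $O(\kappa T)$ in $L^1([0,T];H^4)$. Duhamel's formula and \eqref{Gupper}, applied with $I=[t',T]$, give
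\[
|\Gamma_{[0,T]}[\phi-\phi^0]|\ls\kappa T\cdot T^{1/30}\ll T^{1/30}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:single}}
Take $\theta$ from Lemma \ref{lem:metric} and $\phi$ from Proposition \ref{prop:gain}. For $z\in\mathbb C$, consider the linear equation
\begin{equation}\label{linear}
P_zw:=Pw-zQ_{12}(\phi,w)=0 .
\end{equation}

\emph{Step 1. A high frequency pulse.} We use the expansion of geometric optics \cite{Lax}. Put $J=60(s+4)+4$ and
\[
\widetilde w=e^{i\lambda S}\sum_{j=0}^J\lambda^{-j}A_j .
\]
With $A_{-1}=0$, and with a dot for the derivative along the rays, we require
\[
-2c|\xi|\dot A_j+\big(PS-zQ_{12}(\phi,S)\big)A_j=iP_zA_{j-1}.
\]
At $t=0$ we take $A_j=0$ for $j\geq1$ and $A_0=\chi(T^{1/5}x)$, where $\chi$ is a bump function on the open unit ball with $\chi(0)=1$. Then the $A_j$ are supported in the tube of Lemma \ref{lem:optical}, and
\[
P_z\widetilde w=\lambda^{-J}e^{i\lambda S}P_zA_J .
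\]

Let $\Gamma(t,x)$ be the integral of $-Q_{12}(\phi,S)/(2c|\xi|)$ along the ray from time $0$ to $(t,x)$. It is tame, and $|\Gamma|\ls T$. By induction,
\[
A_j=e^{z\Gamma}B_j,
\]
where $B_j$ is a polynomial in $z$ of degree at most $2j$ with tame coefficients. At the point $\mathsf p=(T,x(T))$, the bound on $PS$ gives $B_0=1+o(1)$, and Proposition \ref{prop:gain} gives $|\Gamma|\gtrsim T^{1/30}$.

Let $w(\,\cdot\,;z)$ be the solution of \eqref{linear} with the data of $\widetilde w$. The data and the coefficients are polynomials in $z$, so $w(\mathsf p;z)$ is an entire function. There is an exponent $N_0$, depending only on $s$, such that for all $\lambda\geq1$
\begin{align}
\|w[0]\|_s&\ls T^{N_0}\lambda^{s+1}&&\text{if }|z|\leq1,\label{wdata}\\
|(w-\widetilde w)(\mathsf p;z)|&\ls T^{N_0}\lambda^{2-J}&&\text{if }|z|\leq T^{-1},\label{werror}
\end{align}
and such that the coefficients of all the $B_j$ are $O(T^{N_0})$. The bound \eqref{werror} follows from the energy inequality for $\p(w-\widetilde w)$ in $H^2$ and Sobolev's inequality. Indeed, for $|z|\leq T^{-1}$ both $e^{z\Gamma}$ and the Gronwall factor are bounded.

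\medskip
\emph{Step 2. A large Taylor coefficient.} Fix an integer $N>N_0$, and put $\lambda=T^N$ and $l=60(s+4)N$. The coefficient of $z^l$ in $\widetilde w(\mathsf p;z)$ has modulus
\[
\frac{|\Gamma(\mathsf p)|^l}{l!}\big(1+o(1)+O(T^{N_0}\lambda^{-1})\big)\gtrsim T^{l/30}.
\]
By \eqref{werror} and Cauchy's inequality, the coefficient of $z^l$ in $w(\mathsf p;z)$ differs from it by
\[
O(T^{l+N_0}\lambda^{2-J})=O(T^{N_0}\lambda^{-2})=O(1).
\]
We now apply Cauchy's inequality on the circle $|z|=T^{-1/60}$. It provides a point $z$ of this circle with
\[
|w(\mathsf p;z)|\gtrsim T^{l/30}\,T^{-l/60}=\lambda^{s+4}.
\]
Fix this $z$, and divide $w$ by its value at $\mathsf p$. By \eqref{wdata}, we obtain a solution of \eqref{linear} with $C_c^\infty$ data such that
\[
\|w[0]\|_s\ls\lambda^{-2},\qquad w(\mathsf p)=1 .
\]

\medskip
\emph{Step 3. Blow-up.} For \eqref{single} we prescribe the data of $\theta_1$, $\theta_2$, $z\phi$ and $-\log(1-w)$. They belong to $C_c^\infty$ and have norm $O(T^{-1/60})$, which is at most $\ve$ if $T=\lceil C\ve^{-60}\rceil$.

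Suppose that a smooth solution exists on $[0,T]\times\R^3$. By uniqueness, its first three components are $\theta_1,\theta_2,z\phi$. Its last component $\psi$ satisfies
\[
P(1-e^{-\psi})=e^{-\psi}\big(P\psi-(\p_t\psi)^2+c^2\nabla\psi\cdot\nabla\psi\big)=zQ_{12}(\phi,1-e^{-\psi}).
\]
Hence $1-e^{-\psi}=w$. At $\mathsf p$ this gives $e^{-\psi}=0$, which is impossible. \qed

\section{Lower bounds for the lifespan}
We prove Theorem \ref{thm:lower}. By persistence of regularity we may take $s=2n+3$. Put $U=\p u$, $\mathcal N=\Box u$, and
\[
I(t)=\int_0^t\|U\|_{W^{1,\infty}}\,dt' .
\]
While $U$ is small, we can solve \eqref{general} for $\p_t^2u$ and write $\mathcal N=B(U)\nabla U+H(U)$, where $B,H$ are smooth, $B(0)=0$ and $H=O(|U|^2)$. The standard energy and Moser inequalities \cite[Chapter 6]{Ho} give
\[
\|U(t)\|_{H^s}\ls\ve e^{C_1I(t)},\qquad\|\mathcal N\|_{H^{s-1}}\ls\|U\|_{W^{1,\infty}}\|U\|_{H^s},
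\]
and hence
\begin{equation}\label{energy}
\|\mathcal N\|_{L^1([0,t];H^{s-1})}\ls\ve e^{C_1I(t)} .
\end{equation}
The solution can be continued as long as $\|U\|_{H^s}$ stays small.

We use the Strichartz estimates \cite{KT}, summed over dyadic frequencies, in the form
\begin{equation}\label{strichartz}
\|\p u\|_{L^q([0,t];W^{l,r})}\ls\|\p u(0)\|_{H^{l+n}}+\|\Box u\|_{L^1([0,t];H^{l+n})} .
\end{equation}
This holds for $(q,r)=(2,\infty)$ and $(8/3,4)$ if $n\geq4$, and for $(5/2,\infty)$ if $n=3$. For $n=3$ and $(q,r)=(2,\infty)$ it holds with an additional factor $\log^{1/2}(2+t)$; see \cite{JWY}.

Let $n=3$, and make the bootstrap assumption $I\leq1$. By \eqref{energy} and \eqref{strichartz},
\[
I(t)\ls\ve\,t^{1/2}\log^{1/2}(2+t).
\]
This improves the assumption for $t\leq c_0\ve^{-2}/\log(1/\ve)$.

Let $n\geq4$ and $t\leq c_0\ve^{-2}\log^2(1/\ve)$. We now make the bootstrap assumption $e^{C_1I}\leq\ve^{-1/8}$. By \eqref{energy} and \eqref{strichartz}, $\|U\|_{L^{8/3}W^{n+2,4}}\ls\ve^{7/8}$. Therefore
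\[
\|\mathcal N\|_{L^1H^{n+1}}\ls\|U\|^2_{L^2W^{n+2,4}}\ls t^{1/4}\ve^{7/4}\leq\ve .
\]
A second use of \eqref{strichartz} gives
\[
I(t)\leq t^{1/2}\|U\|_{L^2W^{1,\infty}}\ls t^{1/2}\ve\leq c_0^{1/2}\log(1/\ve).
\]
For small $c_0$ this improves the bootstrap assumption, and the proof is complete. \qed

\end{document}
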